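\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{df}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ga}{\mathfrak a}
\newcommand{\g}{\mathfrak g}
\newcommand{\hc}{\mathcal H}
\newcommand{\xc}{\mathcal X}
\newcommand{\cc}{\mathcal C}
\newcommand{\dc}{\mathcal D}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}
\title{Characteristic numbers of Gelfand--Fuks and Hopf-cyclic classes on measured families of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Gelfand--Fuks characteristic classes of foliations satisfy no linear relations if the base is allowed to be a compact foliated space with an invariant transverse measure. This holds in every codimension, with or without a framing, and also in the volume preserving, symplectic and holomorphic cases. The examples are real analytic and fibre over a closed manifold which depends only on the degree. We deduce that the Connes--Moscovici characteristic map is injective on the whole periodic Hopf-cyclic cohomology of $\hc_n$, for the crossed product of a commutative algebra by a finitely generated group with its positive invariant trace. In the last section we approximate the examples by almost flat bundles over closed manifolds. The injectivity problem for exact foliations of closed manifolds is not settled here.
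\end{abstract}

\tableofcontents

\section{Definitions and notation}
Fix $n\ge1$. Let $H$ be one of the subgroups $GL_n(\R)$, $SL_n(\R)$, $Sp_n(\R)$, $GL_{n/2}(\C)$ of $GL_n(\R)$, and let $K$ be a closed subgroup of $H\cap O(n)$. We write $\Gamma_H$ for the pseudogroup of local diffeomorphisms of $\R^n$ with differentials in $H$, and $\ga_H$ for its Lie algebra of formal vector fields. For $H=GL_n(\R)$ we write $\ga_n$. Vector fields carry the bracket which comes from the group of diffeomorphisms, that is, minus the usual one.

The {\em Gelfand--Fuks cohomology\/} $H^*(\ga_H,K)$ is the continuous relative Lie algebra cohomology with real coefficients. Thus $H^*(\ga_n)$ is the cohomology of the truncated Weil algebra $W_n$, and $H^*(\ga_n,O(n))=H^*(WO_n)$; see \cite{Fuks}. Let $J^\ell$ be the manifold of $\ell$-jets at $0$ of elements of $\Gamma_H$, divided by the right action of $K$, and let $o\in J^\ell$ be the class of the identity. A Gelfand--Fuks cocycle $\omega$ is the same thing as a closed $\Gamma_H$-invariant form on $J^\ell$ for some large $\ell$ \cite{BH}. When finitely many cocycles are given, we fix such an $\ell$ and write $J=J^\ell$.

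Let $M$ be a closed oriented $m$-manifold with fundamental group $\pi$. Let $\pi$ act on a Cantor set $\Omega$, preserving a finite measure $\rho$. Then
$$
L=(\widetilde M\times\Omega)/\pi
$$
is a compact foliated space with an invariant transverse measure \cite{MS}. A function or a form on $L$ is called smooth if it is smooth along the leaves and all its leafwise derivatives are continuous. An $m$-form can be integrated along the leaves and then against $\rho$. We denote this integral by $\int_L$. It vanishes on exact forms.

\begin{df}\rm
A {\em $(\Gamma_H,K)$-structure\/} on $L$ consists of an open cover $\{O_i\}$, of smooth maps $s_i:O_i\to J^1$, and of elements $g_{ij}(y)\in\Gamma_H$ for $y\in O_i\cap O_j$. The maps $g_{ij}(y)$ are defined on a fixed ball, depend continuously on $y$, and are locally constant along the leaves. We require that $s_i=g_{ij}s_j$, and that $g_{ij}g_{jk}=g_{ik}$ near the point of $\R^n$ which lies under $s_k$.
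\end{df}

So each leaf carries a Haefliger structure with a reduction of the normal bundle to $K$, and these structures vary continuously with the leaf. The fibres of $J\to J^1$ are contractible. Hence the $s_i$ lift to compatible maps into $J$, uniquely up to homotopy. The forms $s_i^*\omega$ then agree on the overlaps, and for $[\omega]\in H^m(\ga_H,K)$ we obtain the {\em characteristic number}
$$
\langle\omega,L\rangle=\int_Ls^*\omega .
$$
For a finite set $\Omega$ the space $L$ would be a closed manifold, and this would be the usual characteristic number of Bott and Haefliger.

Next we recall the Hopf-cyclic form of these classes \cite{CM}. Let $F$ be the bundle of positive frames of the flat torus $\T^n=\R^n/\Z^n$, and let $G=\Diff^+(\T^n)$. The Connes--Moscovici Hopf algebra $\hc_n$ acts on $A_0=C^\infty_c(F)\rtimes G$. Its generators are the horizontal and vertical vector fields on $F$, and operators which multiply $fU_g$ by functions of the jets of $g$. Integration of the coefficient of $U_1$ against the canonical volume form of $F$ is a trace $\tau$, which is $\delta$-invariant for the modular character $\delta$ of $\hc_n$. For any $\hc_n$-module algebra $A$ with such a trace one has the {\em characteristic map}
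\begin{equation}\label{chi}
\begin{gathered}
\chi:HP^*(\hc_n)\longrightarrow HP^*(A),\\
\chi(h^1\otimes\dots\otimes h^k)(a_0,\dots,a_k)=\tau\bigl(a_0\,h^1(a_1)\cdots h^k(a_k)\bigr).
\end{gathered}
\end{equation}
Here $HP^*(\hc_n)$ has coefficients in $\C_\delta$, and it is isomorphic to $\bigoplus_mH^m(\ga_n)\otimes\C$.

Crainic \cite{Crain}, Khalkhali and Rangipour \cite{KR}, and Nikonov and Sharygin \cite{NS} extended \eqref{chi} to higher traces and to coefficients. In their language $\chi$ is the cup product with the class of $\tau$. These constructions leave aside the question whether the resulting cyclic classes are nonzero on algebras of geometric origin. For $\hc_n$ this is a form of the question, open since the 1970s, whether the map of Bott and Haefliger
\begin{equation}\label{BHmap}
H^*(\ga_H,K)\longrightarrow H^*(B(\Gamma_H,K);\R)
\end{equation}
is injective. Here $B(\Gamma_H,K)$ classifies Haefliger structures with a $K$-reduction. For real foliations of codimension one the answer is positive, by the examples of Roussarie and Thurston. In higher codimension Kamber and Tondeur \cite{KT}, Baker \cite{Baker}, Heitsch \cite{Hei} and Hurder found independent families of classes, using mainly lattices in Lie groups and residue formulas; see the surveys \cite{Hur1,Hur2}. These families cover only a part of the Vey basis. In the symplectic case, to our knowledge, no real foliation is known on which the Gelfand--Kalinin--Fuks class \cite{GKF,KM} is nonzero.

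The purpose of this paper is to answer the question for measured families. Theorem \ref{main} says that the numbers $\langle\omega,L\rangle$ can be prescribed arbitrarily, for all $n$, $H$ and $K$. Theorem \ref{hopf} says that \eqref{chi} is injective for a crossed product $C(\Omega,C_c^\infty(F))\rtimes\Gamma$ with its positive trace. Theorem \ref{almost} gives closed manifolds with almost flat bundles whose characteristic numbers grow linearly with the volume. We do not prove that \eqref{BHmap} is injective; that would require a finite set $\Omega$.

The proof replaces a lattice by a random diffeomorphism, and it borrows three ideas. Spreading a cycle out into a measure is Thurston's smearing \cite{Th}, which is dual to the smoothing of cochains in \cite{HM}. Since the group has no Haar measure, we use an infinite convolution in the spirit of Dixmier and Malliavin \cite{DM}; for other measures on diffeomorphism groups with invariance properties see \cite{Sh}. Finally, Gaifullin's realization of cycles \cite{Gai} turns the measure into a foliated space.

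\section{Measure cycles and foliated spaces}
We treat two cases at once.

In the {\em local case\/} $U_r$ is the ball of radius $r$ in $\C^n$. We let $\g_r$ be the space of bounded holomorphic vector fields on $U_r$ which are real at real points and generate flows in $\Gamma_H$. The subspace $P_d$ consists of the polynomial fields of degree at most $d$.

In the {\em toric case\/} $H=GL_n(\R)$, $K=1$ and $U_r=\{z\in\C^n/\Z^n:|\mathrm{Im}\,z|<r\}$. We let $\g_r$ be the space of bounded holomorphic vector fields on $U_r$ which are real on $\T^n$. The subspace $P_d$ consists of the trigonometric fields with frequencies $|k|\le d$. In this case $J$ denotes the bundle of $\ell$-frames of $\T^n$.

In both cases $\g=\bigcup_dP_d$ is a Lie algebra and $\dim P_d\le Cd^n$. We write $\|\cdot\|_r$ for the supremum norm on $U_r$, and $C$ for constants which depend only on $n$. Let $p_d:\g_r\to P_d$ be the truncation of the Taylor or Fourier series. The Cauchy estimates give
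\begin{equation}\label{trunc}
\|Y-p_dY\|_{r-\delta}\le C\delta^{-n}e^{-d\delta/2}\|Y\|_r,\qquad 1\le r\le2,\quad 0<\delta<1.
\end{equation}
All maps below are holomorphic, real at real points, and belong to $\Gamma_H$. A function of such maps is called {\em smooth\/} if it is the restriction of a smooth function on an open subset of the Banach space of bounded holomorphic maps on $U_r$. Composition and inversion of maps close to $K$ are smooth operations, at the cost of decreasing $r$. We use them only finitely many times, and always take the maps so close to $K$ that they are defined.

\subsection{A differentiable measure}
The following proposition is our substitute for the Haar measure. The symbol $\E$ denotes expectation.

\begin{prop}\label{diffmeas}
For every small $\varepsilon>0$ there are a compact metrizable probability space $\Theta$ and a continuous family of maps $h(\theta):U_{3/2}\to U_2$, $\theta\in\Theta$, with the following properties.
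\begin{description}
\item[{\rm({\em i\/})}] Each $h(\theta)$ is $\varepsilon$-close to an element of $K$, and $kh$ has the same law as $h$ for all $k\in K$.
\item[{\rm({\em ii\/})}] For each $Y\in\g_2$ there is a function $w_Y\in L^1(\Theta)$ such that, for every smooth $f$,
\begin{equation}\label{ibp}
\frac d{du}\Big|_{u=0}\E\,f(e^{uY}h)=\E\bigl[w_Y\,f(h)\bigr].
\end{equation}
\end{description}
\end{prop}

\begin{proof}
For $j\ge1$ put
$$
\delta_j=\frac1{12j^2},\quad r'_j=r_{j-1}-\delta_j,\quad r_j=r'_j-2\delta_j,\quad d_j=j^4,\quad \varepsilon_j=\varepsilon2^{-j}\delta_j,
$$
where $r_0=2$. Then $r_j>1.58$ for all $j$. Let $\xi_1,\xi_2,\dots$ be independent random vector fields, where $\xi_j\in P_{d_j}$ has a density $q_j$ proportional to $(1-\|\xi\|_{r'_j}/\varepsilon_j)_+$. This density is Lipschitz. The mean value of $1-\|\xi\|$ on the unit ball of an $N$-dimensional normed space is $1/(N+1)$. Hence
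\begin{equation}\label{tv}
\int|\partial_\eta q_j|\,d\xi\le(\dim P_{d_j}+1)\,\|\eta\|_{r'_j}/\varepsilon_j,\qquad\eta\in P_{d_j}.
\end{equation}

Let $\varphi_j^t$ be the flow of $\xi_j$, and put $g_j=\varphi_j^1$. For $|t|\le1$ the flow is defined on $U_{r'_j-\delta_j}$, and it moves points by at most $\varepsilon_j$. By the Cauchy estimates $\|D\varphi^t_j-1\|_{r_j}\le\varepsilon2^{-j}$, and
\begin{equation}\label{pull}
\|(\varphi^t_j)^*Z-Z\|_{r_j}\le C2^{-j}\|Z\|_{r'_j},\qquad Z\in\g_{r'_j}.
\end{equation}
The composition $g^{(j)}=g_1\circ\dots\circ g_j$ is defined on $U_{r_j}$, where $|Dg^{(j)}|\le e^\varepsilon$. Therefore the maps $g^{(j)}$ converge on $U_{3/2}$, uniformly in $(\xi_j)$, to a map $g$ with $\|g-\id\|_{3/2}\le\varepsilon$. We write $g=g^{(j)}\circ g_{>j}$.

We first prove \eqref{ibp} for $g$. Put $Y_0=Y$, and define inductively
$$
\eta_j=p_{d_j}Y_{j-1},\qquad Y_j=g_j^*Y_{j-1}-\int_0^1(\varphi^t_j)^*\eta_j\,dt\ \in\g_{r_j}.
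$$
Note that $\eta_j$ depends only on $\xi_1,\dots,\xi_{j-1}$. Since $d_j\delta_j=j^2/12$, the estimate \eqref{trunc} gives $\|Y_{j-1}-\eta_j\|_{r'_j}\le C2^{-j}\|Y_{j-1}\|_{r_{j-1}}$. Together with \eqref{pull} this gives $\|Y_j\|_{r_j}\le C2^{-j}\|Y_{j-1}\|_{r_{j-1}}$, so that
\begin{equation}\label{decay}
\|Y_j\|_{r_j}\le C^j2^{-j(j+1)/2}\|Y\|_2 .
\end{equation}
The derivative of $g_j$ with respect to $\xi_j$ in the direction $\eta$ equals $Dg_j\cdot\int_0^1(\varphi^t_j)^*\eta\,dt$. Hence $Y_{j-1}\circ g_j=\partial_{\eta_j}g_j+Dg_j\cdot Y_j$, and by induction
$$
Y\circ g=\sum_{i=1}^j\partial_{\eta_i}g+\bigl(Dg^{(j)}\cdot Y_j\bigr)\circ g_{>j}.
$$
Here $\partial_{\eta_i}$ is the derivative with respect to $\xi_i$, all the other variables being fixed. By \eqref{decay} the last term tends to zero uniformly. Now apply the differential of $f$, take expectations, and in the $i$-th term integrate by parts in $\xi_i$. This is allowed because $\eta_i$ does not depend on $\xi_i$. We get \eqref{ibp} with
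$$
w_Y=-\sum_{i\ge1}\frac{\partial_{\eta_i}q_i}{q_i}(\xi_i).
$$
By \eqref{tv} and \eqref{decay}, the $L^1$-norm of the $i$-th term is at most $\varepsilon^{-1}C^i2^{-i(i-1)/2}\|Y\|_2$. So the series converges in $L^1$.

Finally put $h=kg$, where $k\in K$ is independent of $g$ and is distributed according to the Haar measure. The space $\Theta$ is the product of $K$ and of the closed balls which carry the $\xi_j$. Property ({\em i\/}) is clear. Property ({\em ii\/}) follows from the equality $e^{uY}k=k\,e^{uk^*Y}$.
\end{proof}

\subsection{Lie algebra cycles as measures}
By a {\em $p$-cochain\/} we mean a smooth function $f(a_0,\dots,a_p)$ of maps close to $K$ which does not change when all the $a_i$ are replaced by $aa_i$. It is called {\em basic\/} if it also does not change when any one $a_i$ is replaced by $a_ik$, $k\in K$. The coboundary $\delta f$ is the alternating sum over the omitted arguments. For $X_i\in\g$ put
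$$
Df(X_1,\dots,X_p)=\sum_{\sigma\in S_p}\sgn(\sigma)\,\partial_{u_1}\!\cdots\partial_{u_p}\Big|_{u=0}f\bigl(1,e^{u_1X_{\sigma(1)}},\dots,e^{u_pX_{\sigma(p)}}\bigr).
$$
This is the van Est map, and $D\delta=dD$. Indeed, restrict $f$ to a finite-dimensional family $a(u)=e^{u_1X_1}\cdots e^{u_{p+1}X_{p+1}}$. There the formula becomes the chain map $f_0\otimes\dots\otimes f_p\mapsto f_0\,df_1\cdots df_p$ from Alexander--Spanier cochains to forms. By invariance the resulting form is the value of $Df$ on $a^{-1}da$, and it remains to use the Maurer--Cartan equation. If $f$ is basic, then $Df$ is a cochain of the pair $(\g,K)$.

We now attach a basic cocycle to a Gelfand--Fuks cocycle $\omega$. Choose a Riemannian metric on $J$ which is invariant under the left action of $K$. For $y$ near $o$ put $\mathsf c_\lambda(y)=\exp_o(\lambda\exp_o^{-1}y)$. Choose a smooth function $\beta:[0,1]\to[0,1]$ which is $0$ near $0$ and $1$ near $1$. Define smooth simplices $\Sigma(a_0,\dots,a_p):\Delta^p\to J$ by $\Sigma(a_0)=a_0o$ and
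$$
\Sigma(a_0,\dots,a_p)(t)=a_0\,\mathsf c_{\beta(1-t_0)}\Bigl(a_0^{-1}\Sigma(a_1,\dots,a_p)\Bigl(\tfrac{t_1}{1-t_0},\dots,\tfrac{t_p}{1-t_0}\Bigr)\Bigr).
$$
These simplices are compatible with faces and equivariant under left composition. They do not change when $a_i$ is replaced by $a_ik$. By the Stokes formula,
$$
c_\omega(a_0,\dots,a_m)=\int_{\Delta^m}\Sigma(a_0,\dots,a_m)^*\omega
$$
is a basic cocycle. (To extend it smoothly to maps outside $\Gamma_H$, use a local retraction of the space of all jets onto $J$.)

Take $a_0=1$ and $a_i=e^{u_iX_i}$. In the chart $\exp_o^{-1}$ the simplex equals $\sum_il_i(t)u_iX_io+O(|u|^2)$, where $l:\Delta^m\to\Delta^m$ preserves all faces and hence has degree one. So $c_\omega=u_1\cdots u_m\,\omega(X_1,\dots,X_m)/m!+O(|u|^{m+1})$, and therefore
\begin{equation}\label{vanest}
Dc_\omega=\omega .
\end{equation}

An {\em array\/} is a family $x=(g_{ij})_{0\le i,j\le m}$ of maps defined on $U_1$ and close to $K$, with $g_{ii}=\id$. It is {\em flat\/} if $g_{ij}g_{jk}=g_{ik}$ on $U_{1/2}$. For a nonempty set $I\subset\{0,\dots,m\}$, the {\em $I$-face\/} of $x$ is the family $(g_{ij})_{i,j\in I}$. For a flat array the number $c_\omega(x)=c_\omega(g_{i0},\dots,g_{im})$ does not depend on $i$.

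\begin{prop}\label{cycle}
Let $V\subset H^m(\ga_H,K)$ be a finite-dimensional subspace, $m\ge1$, and let $\phi$ be a linear functional on $V$. Fix a space of cocycles representing $V$. Then there are a compact set $\xc$ of flat arrays, arbitrarily close to $K$, and a finite signed measure $\mu$ on $\xc$, such that
\begin{description}
\item[{\rm({\em i\/})}] for every proper $I$, the image of $\mu$ under passage to the $I$-face is zero;
\item[{\rm({\em ii\/})}] $\int c_\omega\,d\mu=\phi[\omega]$ for all the chosen cocycles $\omega$.
\end{description}
\end{prop}

\begin{proof}
First we claim that $V$ injects into the cohomology of the abstract pair $(\g,K)$. In the local case the chain complex of $(\g,K)$ is a direct sum over the weights of the Euler field, and each summand is finite-dimensional in each degree. The continuous cochains form the direct sum of the duals of these summands, and the claim follows. In the toric case put $z_k=e^{2\pi ix_k}$. Then $\g\otimes\C$ contains all the polynomial vector fields in the variables $z_k-1$. These variables are formal coordinates at $x=0$, so the claim follows from the local case.

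Consequently there is a cycle $\zeta$ of the pair $(\g,K)$ with $\omega(\zeta)=\phi[\omega]$. We represent it by a finite sum of terms $X_1\wedge\dots\wedge X_m$, $X_i\in\g$.

Let $h_i=h(\theta_i)$, $0\le i\le m$, be independent copies of the random map of Proposition \ref{diffmeas}. Let $\xc$ be the set of all arrays $(h_i^{-1}h_j)$. On $\Theta^{m+1}$ consider the integrable function
$$
w(\theta_0,\dots,\theta_m)=\sum_{\text{terms of }\zeta}\ \sum_{\sigma\in S_m}\sgn(\sigma)\,w_{X_{\sigma(1)}}(\theta_1)\cdots w_{X_{\sigma(m)}}(\theta_m).
$$
Let $\mu$ be the image in $\xc$ of the measure with density $w$. For a $p$-cochain $f$ put
$$
Rf(a_0,\dots,a_p)=\E\,f(a_0h_0,\dots,a_ph_p),
$$
where the $a_i$ are now defined on $U_2$. The operator $R$ commutes with $\delta$, and $Rf$ is always basic, by Proposition \ref{diffmeas}({\em i\/}). Applying \eqref{ibp} to each of $h_1,\dots,h_m$ in turn, we get
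\begin{equation}\label{key}
\E\bigl[w\,f(h_0,\dots,h_m)\bigr]=(DRf)(\zeta)
\end{equation}
for every $m$-cochain $f$.

It is enough to prove ({\em i\/}) when $I$ is the complement of one index $i$. For $i\ge1$ the face does not depend on $\theta_i$. Moreover $\E w_X=0$, by \eqref{ibp} with $f=1$. So the image of $\mu$ is zero. Now let $i=0$. Let $f$ be a polynomial in finitely many Taylor or Fourier coefficients of the maps $a_i^{-1}a_j$, $0\le i,j\le m-1$. It is an $(m-1)$-cochain. By the cases already proved and by \eqref{key},
$$
\E\bigl[w\,f(h_1,\dots,h_m)\bigr]=\E\bigl[w\,\delta f(h_0,\dots,h_m)\bigr]=(dDRf)(\zeta)=0 .
$$
Such polynomials are dense among the continuous functions on the compact set of faces. This proves ({\em i\/}).

For ({\em ii\/}), the prism formula shows that $Rc_\omega-c_\omega$ is, up to sign, the coboundary of
$$
b(a_0,\dots,a_{m-1})=\sum_{i=0}^{m-1}(-1)^i\,\E\,c_\omega(a_0,\dots,a_i,a_ih_i,\dots,a_{m-1}h_{m-1}).
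$$
This cochain is basic, since $c_\omega$ is basic and $kh_i$ has the same law as $h_i$. Hence \eqref{key} and \eqref{vanest} give $\int c_\omega\,d\mu=(Dc_\omega)(\zeta)=\omega(\zeta)$.
\end{proof}

\subsection{Realization over the Tomei manifold}\label{tomei}
We recall some facts from \cite{Dav,Gai}. The facets $\Pi_I$ of the $m$-dimensional permutahedron $\Pi$ are indexed by the nonempty proper subsets $I\subset\{0,\dots,m\}$. Two facets meet if and only if one of the subsets contains the other. Let $W$ be the group generated by involutions $s_I$, where $s_I$ and $s_{I'}$ commute whenever $I'\subset I$. Take the chambers $\{w\}\times\Pi$, $w\in W$, and glue the chambers $w$ and $ws_I$ along $\Pi_I$. The result is a contractible smooth manifold $\widetilde M_m$, on which $W$ acts smoothly.

Let $\pi$ be the kernel of the homomorphism $W\to(\Z/2)^m$ which sends $s_I$ to the basis vector with number $|I|$. It acts freely, and $M_m=\widetilde M_m/\pi$ is a closed oriented manifold made of $2^m$ chambers, the {\em Tomei manifold}. The orientation of the chamber $w$ is $(-1)^{|w|}$ times that of $\Pi$, where $|w|$ is the word length. All elements of $\pi$ have even length.

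The next lemma is Gaifullin's construction \cite{Gai}. We include its short proof.

\begin{lemma}\label{gai}
Let $E$ be a nonempty finite family of arrays, each supplied with a sign. Suppose that, for every proper $I$, the sum of the signs of the arrays with any given $I$-face is zero. Then there are a finite $W$-set $N$ and a map $e:N\to E$ with fibres of equal size, such that $e(s_Iv)$ and $e(v)$ have the same $I$-face and opposite signs for all $v\in N$ and all $I$.
\end{lemma}

\begin{proof}
Let $Q_I$ be the set of involutions of $E$ which preserve the $I$-face and reverse the sign. It is nonempty by the hypothesis. Put $N=E\times\prod_IQ_I$, and let $e$ be the first projection. Let $s_I$ send $(y,(\iota_{I'}))$ to $(\iota_Iy,(\iota'_{I'}))$, where $\iota'_{I'}=\iota_I\iota_{I'}\iota_I$ if $I'\subset I$, and $\iota'_{I'}=\iota_{I'}$ otherwise. This is well defined, because $\iota_I$ preserves the $I'$-faces for $I'\subset I$. Clearly $s_I^2=1$.

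Let $I'\subsetneq I$. Both $s_Is_{I'}$ and $s_{I'}s_I$ send $y$ to $\iota_I\iota_{I'}y$. Both conjugate $\iota_{I''}$ by $\iota_I\iota_{I'}$ if $I''\subset I'$, conjugate it by $\iota_I$ if $I''\subset I$ and $I''\not\subset I'$, and leave it unchanged otherwise. So we have an action of $W$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $m\ge1$, let $V\subset H^m(\ga_H,K)$ be a finite-dimensional subspace, and let $\phi$ be a linear functional on $V$. Then there are an action of $\pi=\pi_1(M_m)$ on a Cantor set $\Omega$ with a finite invariant measure, and a $(\Gamma_H,K)$-structure with real analytic transition maps on $L=(\widetilde M_m\times\Omega)/\pi$, such that
$$
\langle\omega,L\rangle=\phi[\omega]\qquad\text{for all }[\omega]\in V.
$$
For $H=GL_n(\R)$ and $K=1$, the transition maps can be chosen to be analytic diffeomorphisms of $\T^n$, arbitrarily close to the identity.
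\end{theorem}

\begin{proof}
We may assume that $\phi\ne0$. Take $\xc$ and $\mu$ from Proposition \ref{cycle}, using the toric case for the last assertion. The proof has three steps.

{\em Finite approximations.} Let $\mathcal Y$ be the compact set of all entries of the arrays in $\xc$. For $k\ge1$ choose a Borel map $\mathcal Y\to\mathcal Y$ with finite image which fixes $\id$ and moves points by less than $1/k$. Apply it to all entries of an array. This operation commutes with passage to faces. So the image of $\mu$ is a finitely supported measure which still satisfies condition ({\em i\/}) of Proposition \ref{cycle}.

On a fixed finite support, that condition is a system of linear equations with integer coefficients. Hence we can approximate our measure within $1/k$ in total variation by a solution $\mu_k$ with rational weights and no larger support. Then $\mu_k\to\mu$ weakly, and the total variations $\|\mu_k\|$ are bounded. After passing to a subsequence, $\|\mu_k\|$ tends to a number $\nu\ge\|\mu\|>0$.

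Clearing the denominators in $\mu_k$ gives a signed family of arrays as in Lemma \ref{gai}. Let $e:N_k\to E_k$ be given by that lemma. For every function $f$ of an array,
\begin{equation}\label{avg}
\frac1{|N_k|}\sum_{v\in N_k}\sgn e(v)\,f(e(v))=\frac1{\|\mu_k\|}\int f\,d\mu_k .
\end{equation}

{\em The limit.} Let $\mathcal P$ be the compact space of signed arrays with entries in $\mathcal Y$. The group $W$ acts on $\mathcal P^W$ by $(\gamma x)(w)=x(\gamma^{-1}w)$. The map $N_k\to\mathcal P^W$ which sends $v$ to the function $w\mapsto e(w^{-1}v)$ is equivariant. The images of the uniform measures on $N_k$ are invariant probability measures. Let $\rho$ be a weak limit of a subsequence of them.

The measure $\rho$ is invariant. It is carried by the closed invariant set of those $x$ for which all the arrays $x(w)$ lie in $\xc$, and $x(ws_I)$ and $x(w)$ have the same $I$-face and opposite signs. By \eqref{avg}, for continuous $f$,
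\begin{equation}\label{lim}
\int\sgn x(1)\,f(x(1))\,d\rho(x)=\frac1\nu\int f\,d\mu .
\end{equation}
Let $\Omega$ be the part of this closed set on which $\sgn x(1)=+1$. It is $\pi$-invariant, and $\sgn x(w)=(-1)^{|w|}$ on it.

The space $\Omega$ is compact and metrizable, and we may replace it by a Cantor extension. To do so, take the Stone space of a countable invariant Boolean algebra of Borel sets which contains a base of the topology. The measure lifts to it. Then multiply by a Cantor probability space with the trivial action.

{\em The structure.} The sets $\Pi\setminus\bigcup_{I\not\ni i}\Pi_I$, $0\le i\le m$, form an open cover of $\Pi$. Choose a smooth $W$-invariant partition of unity $t=(t_0,\dots,t_m)$ on $\widetilde M_m$ subordinate to it. Thus $t_i$ vanishes near $\Pi_I$ when $i\notin I$. The map $t:\Pi\to\Delta^m$ sends $\Pi_I$ into the face spanned by $I$. All such maps are homotopic by convexity, and they have degree one for a suitable orientation of $\Pi$.

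Let $O_i\subset L$ be the set on which $t_i>0$. At a point of the chamber $w$ on the leaf $x$, let $(g_{ij})$ be the array $x(w)$. If a point of $O_i\cap O_j$ lies on the wall $\Pi_I$, then $i,j\in I$. So $g_{ij}$ has the same value on both sides of the wall. Thus $g_{ij}$ is well defined and continuous on $O_i\cap O_j$, and it is locally constant along the leaves. On $O_i$ put
$$
s_i=\Sigma(g_{i0},\dots,g_{im})(t).
$$
Near the wall $\Pi_I$ only the maps $g_{ij}$ with $j\in I$ enter this formula, so $s_i$ is smooth. The arrays are flat, so $s_i=g_{ij}s_j$. We have obtained a $(\Gamma_H,K)$-structure, together with a lift to $J$.

The integral of $s^*\omega$ over the chamber $w$ of the leaf $x$ equals $(-1)^{|w|}c_\omega(x(w))$. Sum over the $2^m$ chambers of $M_m$, half of which have even length. The invariance of $\rho$ and \eqref{lim} give
$$
\langle\omega,L\rangle=2^{m-1}\int\sgn x(1)\,c_\omega(x(1))\,d\rho(x)=\frac{2^{m-1}}\nu\,\phi[\omega].
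$$
It remains to multiply $\rho$ by $2^{1-m}\nu$.
\end{proof}

\begin{cor}
On measured families of real analytic Haefliger structures:
\begin{description}
\item[{\rm({\em i\/})}] all the classes of the Vey bases of $H^*(W_n)$ and $H^*(WO_n)$, rigid or variable, are linearly independent;
\item[{\rm({\em ii\/})}] the Euler and Pontryagin classes of oriented structures satisfy only the relations which hold in $H^*(\ga_n,SO(n))$;
\item[{\rm({\em iii\/})}] the Gelfand--Kalinin--Fuks class is nonzero on some family of transversely area preserving structures of codimension two.
\end{description}
\end{cor}

\begin{proof}
Apply Theorem \ref{main} with the corresponding $H$ and $K$. For ({\em iii\/}), recall that the class is nonzero in $H^7(\ga_{SL_2(\R)})$ \cite{GKF,KM}.
\end{proof}

\section{Pairings}
In this section we pass from characteristic numbers to cyclic cohomology. From now on we are in the toric case, and the coefficients are complex.

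\subsection{The characteristic map with parameters}
Let a countable group $\Gamma$ act on a Cantor set $\Omega$, preserving a probability measure $\rho$. Let $\alpha:\Gamma\times\Omega\to G$ be a cocycle which is continuous for the $C^\infty$ topology. Then $\Gamma$ acts on $\Omega\times F$ by $\gamma(x,u)=(\gamma x,\alpha(\gamma,x)u)$. Put
$$
B=C(\Omega,C^\infty_c(F)),\qquad A=B\rtimes\Gamma .
$$
The algebra $A$ is a dense $*$-subalgebra of $C_0(\Omega\times F)\rtimes\Gamma$. The Hopf algebra $\hc_n$ acts on $A$ by the formulas which define its action on $A_0$, applied for each $x\in\Omega$. Integrating the coefficient of $U_1$ against $\rho$ and the volume form of $F$, we get a positive $\delta$-invariant trace. We denote its characteristic map by $\chi_A$.

Cochains on $A$ are required to be continuous on each product $BU_{\gamma_0}\times\dots\times BU_{\gamma_k}$. No condition is imposed on their dependence on the $\gamma_i$. The {\em homogeneous\/} cochains, which vanish unless $\gamma_0\cdots\gamma_k=1$, form a direct summand of the cyclic complex.

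Let $\cc_q$ be the continuous dual of the space of continuous maps from $\Omega$ to the compactly supported $q$-forms on $F$. The {\em Bott complex\/} $C^p(\Gamma;\cc_q)$ consists of the alternating equivariant functions $\Gamma^{p+1}\to\cc_q$. Its differentials are the group coboundary and the boundary of currents.

Connes \cite[III.2.$\delta$, Theorem 14]{C94} defined a map $\Phi$ from the Bott complex to the homogeneous part of the $(b,B)$-complex. It takes the group coboundary to $b$ and the boundary of currents to $B$. The construction and the proof of these relations are algebraic: they use only a graded commutative differential algebra with an action of $\Gamma$, and cochains with values in its dual. So $\Phi$ is defined in our situation. For the trivial group it is, up to nonzero constants, the Hochschild--Kostant--Rosenberg map
\begin{equation}\label{hkr}
\lambda\longmapsto\bigl((b_0,\dots,b_q)\mapsto\lambda(b_0\,db_1\cdots db_q)\bigr).
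\end{equation}

We use the following theorem of Connes and Moscovici \cite[\S7, Theorem 11]{CM}; see also \cite{Mos}. It concerns the algebra $A_0$. The flat connection defines a $G$-equivariant family of simplices $\sigma(g_0,\dots,g_p):\Delta^p\times F\to J$. They lie in the fibres of $J\to F$, are compatible with faces, and depend smoothly on the jets of the $g_i$. For a cocycle $\omega$ of $\ga_n$, the forms
$$
\dc\omega(g_0,\dots,g_p)=\int_{\Delta^p}\sigma(g_0,\dots,g_p)^*\omega
$$
make up a cocycle in the Bott complex of $G$. {\em There is a periodic Hopf-cyclic cocycle $\kappa(\omega)$ such that $\chi(\kappa(\omega))=\Phi(\dc\omega)$ as multilinear forms on $A_0$. The map $\kappa$ induces an isomorphism $\bigoplus_mH^m(\ga_n)\to HP^*(\hc_n)$.}

Let $\dc^\Omega\omega\in C^*(\Gamma;\cc_*)$ be obtained from $\dc\omega$ by substituting the values of $\alpha$ for the $g_i$ and integrating against $\rho$. Consider elements $b_iU_{\gamma_i}\in A$ with $\gamma_0\cdots\gamma_k=1$. For $x\in\Omega$ put $x_0=x$ and $x_{i+1}=\gamma_i^{-1}x_i$, and form the elements $b_i(x_i)U_{\alpha(\gamma_i,x_{i+1})}$ of $A_0$. The value of $\chi_A(\kappa(\omega))$ on the $b_iU_{\gamma_i}$ is the integral over $x$ of the value of $\chi(\kappa(\omega))$ on these elements. The same holds for $\Phi(\dc^\Omega\omega)$ and $\Phi(\dc\omega)$. Therefore
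\begin{equation}\label{CMpar}
\chi_A(\kappa(\omega))=\Phi(\dc^\Omega\omega).
\end{equation}

\subsection{Injectivity of Connes' map}
For manifolds the following statement is due to Connes \cite{C94} and to Brylinski and Nistor \cite{BN}. We check that it survives the introduction of parameters.

\begin{prop}\label{phi}
The map $\Phi$ embeds the direct sum of the total cohomology groups of the Bott complex into $HP^*(A)$.
\end{prop}

\begin{proof}
The algebra $B$ has local units, so it is $H$-unital. We may therefore insert its multipliers in the homotopies below \cite{Wod}.

We first show that \eqref{hkr} is a quasi-isomorphism from $\cc_*$, with the zero differential, to the continuous Hochschild complex of $B$. This is the usual argument with the amenability of $C(\Omega)$ \cite{Joh}. For a finite partition of $\Omega$ into clopen sets $O$, consider the operator
$$
\psi\longmapsto\sum_O\psi(1_O\,\cdot\,,\dots,1_O\,\cdot\,).
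$$
It is homotopic to the identity by the standard homotopy built from the separability idempotent $\sum_O1_O\otimes1_O$. This idempotent is the average of $f\otimes f$ over the functions $f$ with values $\pm1$ which are constant on the sets $O$. So the operators and the homotopies are bounded uniformly in the partition. Their pointwise limits along an ultrafilter of finer and finer partitions give a homotopy equivalence of the Hochschild complex with its subcomplex of $C(\Omega)$-multilinear cochains.

The latter is the Hochschild complex of $C^\infty_c(F)$ with values in the Banach space of measures on $\Omega$. Connes' form of the Hochschild--Kostant--Rosenberg theorem \cite{C85,Pf} is proved by comparing two continuously split projective resolutions. So it is given by a continuous homotopy equivalence, and it remains true with values in a Banach space.

Now let $\widetilde C^k$ be the space of families of continuous $(k+1)$-linear forms on $B$, indexed by $\Gamma^{k+1}$. We view them as Hochschild cochains on the algebra of finite $\Gamma\times\Gamma$ matrices over $B$, supported on the tensors $b_0e_{\gamma_0\gamma_1}\otimes\dots\otimes b_ke_{\gamma_k\gamma_0}$. The group $\Gamma$ acts on $\widetilde C$, and the invariants are the homogeneous cochains on $A$. Let $\widetilde D$ be the complex of all alternating functions $\Gamma^{p+1}\to\cc_*$, with the group coboundary. Its invariants form the Bott complex.

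The matrix algebra is the crossed product for the action of $\Gamma$ on $\Gamma\times\Omega\times F$. So Connes' formula defines an equivariant chain map $\widetilde D\to\widetilde C$, which is $\Phi$ on the invariants. Restriction to $\gamma_0=\gamma_1=\dots=1$ is a quasi-isomorphism on both sides. For $\widetilde D$ this is the contractibility of a simplex, and for $\widetilde C$ it is Morita invariance. After this restriction our map becomes \eqref{hkr}. Hence it is a quasi-isomorphism.

Both complexes are bounded below and consist of direct summands of coinduced $\Gamma$-modules. So the map is also a quasi-isomorphism on the invariants. Thus $\Phi$ is a map of mixed complexes which identifies the Hochschild cohomology of the Bott complex with the homogeneous part of that of $A$. It follows that it does the same for cyclic and for periodic cyclic cohomology. The periodic cohomology of the Bott complex is the direct sum of its total cohomology groups.
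\end{proof}

\subsection{The pairing with the fundamental class}
Let $\Omega$ and $L$ be given by the last assertion of Theorem \ref{main}, and normalize the measure. The maps $g_{ij}$ define a flat $\T^n$-bundle along the leaves of $L$. Since $\widetilde M_m$ is simply connected, this bundle is associated with a cocycle $\alpha:\pi\times\Omega\to G$. Each $\alpha(\gamma,\cdot)$ is a finite product of transition maps, so it is continuous.

\begin{prop}\label{bott}
Let $\omega$ be a cocycle of degree $m$. If $\dc^\Omega\omega$ is a coboundary in $C^*(\pi;\cc_*)$, then $\langle\omega,L\rangle=0$.
\end{prop}

\begin{proof}
Consider the bundles $Z=(\widetilde M_m\times\Omega\times F)/\pi$ and $Z_J=(\widetilde M_m\times\Omega\times J)/\pi$ over $L$. The invariant form $\omega$ defines a closed form on $Z_J$. Choose an equivariant smooth partition of unity $\{\psi_\gamma\}_{\gamma\in\pi}$ on $\widetilde M_m$. The formula
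$$
\lambda\longmapsto\lambda^\flat=\sum_{\gamma_0,\dots,\gamma_p}\psi_{\gamma_0}\,d\psi_{\gamma_1}\wedge\dots\wedge d\psi_{\gamma_p}\wedge\lambda(\gamma_0,\dots,\gamma_p),
$$
with the usual signs, is a chain map from the Bott complex to the currents on $Z$. It is also a chain map from cochains with values in forms on $F$ or $J$, continuous in $\Omega$, to forms on $Z$ or $Z_J$. By the hypothesis,
\begin{equation}\label{zero}
\int_Z(\dc\omega)^\flat\wedge\eta=0
\end{equation}
for every closed compactly supported form $\eta$ on $Z$ of degree $\dim F$.

The map $J\to F$ is a principal bundle with a unipotent structure group, and $G$ acts on it by automorphisms. So any point $y\in J$ can be joined, equivariantly, to the simplex $\sigma(g_0,\dots,g_p)$ in its fibre by orbits of one-parameter subgroups. Integrate $\omega$ over the resulting cones. By the Stokes formula we get a cochain with values in forms on $J$ whose total coboundary is, up to sign, the difference between $\omega$ and the pull-back of $\dc\omega$. Hence $(\dc\omega)^\flat$ is cohomologous to $\tilde s^*\omega$ for any smooth section $\tilde s:Z\to Z_J$.

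We construct $\tilde s$ and $\eta$ as follows. All the $g_{ji}$ are close to the identity, so on $O_i$ the convex combination
\begin{equation}\label{triv}
\varphi_i=\sum_jt_j\,g_{ji}
\end{equation}
is a diffeomorphism of $\T^n$. We have $\varphi_i=\varphi_j\circ g_{ji}$. So the $\varphi_i$ trivialize the torus bundle, and they identify $Z$ with $L\times F$ and $Z_J$ with $L\times J$. Let $\tilde s$ be the section given in this trivialization by the flat connection of $\T^n$. Let $\eta$ be the pull-back of a top form on $F$ with integral $1$, supported in a small ball around the standard frame at $0$.

Contracting the ball and using the Stokes formula, we see that the integral \eqref{zero} equals the integral of $\omega$ over the section $L\times\{o\}$ of $Z_J$. In the same trivialization, the section $s$ of Theorem \ref{main} is a map $L\to J$ with values close to $o$. So it is homotopic to the constant section, and the integral equals $\langle\omega,L\rangle$.
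\end{proof}

The results of this section combine into the following theorem.

\begin{theorem}\label{hopf}
For every $n$ there are a finitely generated group $\Gamma$, an action of $\Gamma$ on a Cantor set $\Omega$ with an invariant probability measure, and a continuous cocycle from $\Gamma\times\Omega$ to the group of analytic diffeomorphisms of $\T^n$, such that the characteristic map
$$
\chi_A:HP^*(\hc_n)\longrightarrow HP^*\bigl(C(\Omega,C^\infty_c(F))\rtimes\Gamma\bigr)
$$
of the positive invariant trace is injective.
\end{theorem}

\begin{proof}
The space $H^*(\ga_n)$ is finite-dimensional. Choose a homogeneous basis $\phi_1,\dots,\phi_r$ of the real dual of its part of positive degree. For each $\phi_k$ take the group $\pi_k$, the space $\Omega_k$, the cocycle $\alpha_k$ and the foliated space $L_k$ given by Theorem \ref{main}. Let $\Gamma$ be the free product of the $\pi_k$, and let $\Omega=\prod_k\Omega_k$ with the normalized product measure. The group $\pi_k$ acts on the $k$-th factor, with the cocycle $\alpha_k$. This defines an action of $\Gamma$ and a cocycle.

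Suppose that $\chi_A$ kills the class $\kappa(\sum_m\omega_m)$, where $\omega_m$ is a cocycle of degree $m$. By \eqref{CMpar} and Proposition \ref{phi}, each $\dc^\Omega\omega_m$ is a coboundary. For $m=0$ this means that the constant $\omega_0$ is zero.

Let $m>0$, and let $\phi_k$ have degree $m$. Restrict the Bott complex to the subgroup $\pi_k$, and to test forms which depend only on the $k$-th factor of $\Omega$. This is a chain map, so $\dc^{\Omega_k}\omega_m$ is a coboundary. By Proposition \ref{bott} we have $\langle\omega_m,L_k\rangle=0$, that is, $\phi_k[\omega_m]=0$. Hence $[\omega_m]=0$.
\end{proof}

\section{Comparison with closed manifolds}
The space $L$ was obtained as a limit of finite coverings of $M_m$. We finish by describing the structure which these coverings carry. Let $\theta$ be a $1$-form on a manifold with values in the vector fields on $\T^n$, that is, a connection in the trivial torus bundle. It defines a foliation of codimension $n$, transverse to the fibres, exactly when its curvature $d\theta+\frac12[\theta,\theta]$ vanishes. For a cochain $\omega$ of $\ga_n$, let $\omega(\theta)$ be the form obtained by evaluating $\omega$ on the jet of $\theta$ at $0\in\T^n$.

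\begin{theorem}\label{almost}
Let $m\ge1$, and let $\phi\ne0$ be a real linear functional on $H^m(\ga_n)$. There are finite coverings $M^{(k)}\to M_m$, of degrees $n_k$, and connections $\theta_k$ in $M^{(k)}\times\T^n$ with the following properties. All norms refer to a fixed metric on $M_m\times\T^n$.
\begin{description}
\item[{\rm({\em i\/})}] Each derivative of $\theta_k$ is bounded uniformly in $k$.
\item[{\rm({\em ii\/})}] The curvature of $\theta_k$ tends to zero uniformly, together with each of its derivatives.
\item[{\rm({\em iii\/})}] There is a constant $c>0$ such that $n_k^{-1}\int_{M^{(k)}}\omega(\theta_k)\to c\,\phi[\omega]$ for every cocycle $\omega$ of degree $m$.
\end{description}
\end{theorem}

\begin{proof}
We use the notation of the proof of Theorem \ref{main} in the toric case. Let $N_k^+\subset N_k$ be the $\pi$-invariant set on which the sign is positive, and put $M^{(k)}=(\widetilde M_m\times N_k^+)/\pi$. As before, the arrays $e(w^{-1}v)$ define locally constant maps $g_{ij}$ on the sets $O_i\cap O_j$. These arrays need not be flat, but each of their entries is within $1/k$ of the corresponding entry of an array in $\xc$. Define $\varphi_i$ by \eqref{triv}, and put
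$$
\theta_k=-\sum_it_i\,(d\varphi_i)\circ\varphi_i^{-1},
$$
where $d$ is the differential along $M^{(k)}$.

On each chamber this form, with all its derivatives, is a continuous function of the array, and the arrays range over a compact set. This gives ({\em i\/}). For a flat array $(d\varphi_i)\circ\varphi_i^{-1}$ does not depend on $i$, and the curvature is zero. So ({\em ii\/}) follows from uniform continuity.

Let $f(x)$ be the integral of $\omega(\theta)$ over $\Pi$ for the array $x$. By \eqref{avg} and \eqref{lim}, the numbers $n_k^{-1}\int\omega(\theta_k)$ converge to a fixed positive multiple of $\int_L\omega(\theta)$, where $\theta$ is given on $L$ by the same formula. On $L$ the form $\omega(\theta)$ is the pull-back of $\omega$ by the section $\varphi_i^{-1}o$ of $Z_J$. We saw in the proof of Proposition \ref{bott} that its integral is $\langle\omega,L\rangle$. This proves ({\em iii\/}).
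\end{proof}

\begin{rem}\rm
If the connections $\theta_k$ could be replaced by exactly flat ones with the same limit in ({\em iii\/}), then \eqref{BHmap} would be injective for framed foliations. We do not know whether this is possible. The measure of Proposition \ref{diffmeas} involves infinitely many independent parameters, and our argument does not reduce them to a finite set. Theorems \ref{main} and \ref{almost} do show that any universal relation between secondary classes would be special to closed leaves and exact integrability. It could not persist for foliated spaces with an invariant measure, nor, in the framed case, for uniformly almost flat bundles.
\end{rem}

\end{document}
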